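\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\wt}{\widetilde}
\newcommand{\op}[1]{\operatorname{#1}}

\title[Real analyticity near branch points]{Real analyticity of area-minimizing currents near strongly non-isolated branch points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $T$ be an $n$-dimensional area-minimizing rectifiable current in $\R^{n+m}$. Consider an $(n-2)$-strongly non-isolated branch point of density $q$ and branching order $p/q$, with $p,q$ coprime. Krummel and Wickramasekera proved that near such a point the support of $T$ is a disk with a $C^{1,\mu}$ parameterization. Under the same hypotheses, and for all $p$ and $q$, we prove:
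\begin{itemize}
\item[1.] \emph{Analytic singular set}: the singular set is a real analytic $(n-2)$-dimensional submanifold.
\item[2.] \emph{Analytic parameterization}: the support is the image of an injective branched immersion which is real analytic across the branch set.
\item[3.] \emph{Convergent asymptotics}: the current has a convergent expansion, without logarithms, in fractional powers of the distance to the branch set.
\end{itemize}
The first statement was known for two-valued graphs. The other two appear to be new for every $q\ge2$ when $n\ge3$. All three follow from a regularity theorem for branched solutions of the minimal surface system, which assumes neither minimality nor embeddedness.
\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be an $n$-dimensional locally area-minimizing rectifiable current in an open subset of $\R^{n+m}$. A \emph{branch point} of $T$ is an interior singular point at which some tangent cone is supported on a plane. We determine the regularity of $T$ near the branch points at which its support is known, by \cite{KW3,KW4}, to be a disk.

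\subsection{Historical context}
Almgren \cite{Alm} proved that $\op{sing}T$ has Hausdorff dimension at most $n-2$. Its rectifiability was established by De~Lellis, Minter and Skorobogatova (see \cite{DMS}) and, independently, by Krummel and Wickramasekera (see \cite{KW3,KW4}). For $n=2$, the work of Chang \cite{Cha} and Micallef--White \cite{MW} describes $T$ locally as a sum of classical branched minimal disks. A conformal parameterization of such a disk is harmonic, so it is real analytic even at the branch point.

In higher dimensions, Krummel and Wickramasekera isolate a set $\mathcal B$ of rapid-decay branch points, which contains $\mathcal H^{n-2}$-almost all branch points. At almost every $Z\in\mathcal B$ they define a \emph{branching order} $\mathcal O_T(Z)$, the rate at which the sheets of $T$ meet at $Z$. They call a point $Z_0\in\mathcal B$ of density $q$ \emph{$(n-2)$-strongly non-isolated} if, for some arbitrarily small radii $\rho$, there is an $(n-2)$-dimensional subspace $L$ such that the orthogonal projection to $L$ of
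\[
\{Z-Z_0: Z\in\mathcal B\cap\mathbf B_\rho(Z_0),\ \Theta(T,Z)=q,\ \mathcal O_T(Z)\ge\mathcal O_T(Z_0)\}
\]
contains $L\cap\mathbf B_{\rho/2}(0)$. We use the following part of their local structure theorem. Throughout, $\R^n=\C\times\R^{n-2}$ and $n\ge3$.

\begin{theorem}[{\cite[Theorem~A]{KW3}; see \cite[Theorem~1.12]{KW3} and \cite{KW4}}]\label{KW thm}
Let $Z_0$ be a branch point at which $T$ has a unique tangent plane, of multiplicity $q$, and at which $\mathcal O_T(Z_0)$ exists. Suppose that
\begin{enumerate}
\item[{\rm(a)}] $\mathcal O_T(Z_0)=p/q$ with $p,q$ coprime;
\item[{\rm(b)}] $Z_0$ is $(n-2)$-strongly non-isolated.
\end{enumerate}
Then, after a similarity taking $Z_0$ to $0$ and the tangent plane to $\R^n\times\{0\}$, the set $\op{spt}T$ near $0$ is the image of an injective map
\begin{equation}\label{param}
(z,y)\mapsto(g(y)+z^q,\,y,\,f(z,y)),
\end{equation}
where $g,f\in C^{1,\mu_0}$ for some $\mu_0>0$. The singular set near $0$ is the image of $\{z=0\}$. It consists of points of $\mathcal B$ with density $q$ and branching order $p/q$. Moreover
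\begin{equation}\label{KW exp}
f(z,y)=\psi(z^q,y)+\op{Re}(cz^p)+e(z,y),
\end{equation}
where $\psi\in C^{1,\mu_0}$, $c\in\C^m\setminus\{0\}$ and
\[
|e|\le C|(z^q,y)|^{p/q+\mu_0},\qquad |z|^{1-q}|D_ze|+|D_ye|\le C|(z^q,y)|^{p/q-1+\mu_0}.
\]
\end{theorem}

As explained in \cite[Remark~1.13]{KW3}, finer asymptotics require higher regularity of the singular set and of the tangent data along it. That regularity is left open there.

\subsection{Statements of the main theorems}

\begin{theorem}\label{main thm}
Let $T$ and $Z_0$ satisfy the hypotheses of Theorem~\ref{KW thm}. Represent $\op{spt}T$ by \eqref{param} in coordinates with $Dg(0)=0$. Then the following hold near the origin.
\begin{enumerate}[itemsep=2mm]
\item[{\rm(A)}] The functions $g$ and $f(0,\cdot)$ are real analytic. Thus the image of $\{z=0\}$ is a real analytic submanifold. The tangent plane varies analytically along it.

\item[{\rm(B)}] There is a homeomorphism $(z,y)\mapsto(\zeta(z,y),y)$ between neighborhoods of $0$, with $\zeta(0,y)=0$, such that
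\[
\mathbf F(z,y)=\big(g(y)+\zeta(z,y)^q,\ y,\ f(\zeta(z,y),y)\big)
\]
is real analytic. It has the form
\begin{equation}\label{weierstrass}
\mathbf F(z,y)=\mathbf F(0,y)+\op{Re}\big(z^q\,\mathbf a(z,y)\big)+|z|^{2q}\,\mathbf b(z,y),
\end{equation}
where $\mathbf a,\mathbf b$ are real analytic and $\mathbf a$ is holomorphic in $z$. The $n$ vectors $\op{Re}\mathbf a(0,y)$, $\op{Im}\mathbf a(0,y)$, $D_{y_j}\mathbf F(0,y)$ are linearly independent.

\item[{\rm(C)}] The function $f(\rho e^{i\theta},y)$ of $(\rho,\theta,y)$ extends real analytically across $\rho=0$. In particular
\[
f(\rho e^{i\theta},y)=\sum_{k\ge0}\rho^kf_k(\theta,y),
\]
with analytic coefficients and uniform convergence. For some $c\in\C^m\setminus\{0\}$ and every $q^{\rm th}$ root of unity $\nu$,
\begin{equation}\label{separation}
f(z,y)-f(\nu z,y)=\op{Re}\big((1-\nu^p)cz^p\big)+O\big(|z|^p(|z|+|y|)\big).
\end{equation}
\end{enumerate}
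\end{theorem}

Conclusion (B) gives in every dimension the regularity familiar from two-dimensional branched minimal disks. In particular $\op{spt}T$ is subanalytic near $Z_0$. The minimizing property enters only through Theorem~\ref{KW thm}. Everything else is proved in the following setting.

\begin{hypothesis}\label{hyp}
Let $q\ge2$ and $m\ge1$. The function $g$ is of class $C^{1,\gamma}$ near $0\in\R^{n-2}$ for some $\gamma>0$, with values in $\C$ and with $g(0)=0$, $Dg(0)=0$. The function $f$ is continuous near $0\in\C\times\R^{n-2}$, with values in $\R^m$ and $f(0)=0$. Away from $\Gamma=\{(g(y),y)\}$, the $q$ local branches of
\[
u(g(y)+z^q,y)=f(z,y)
\]
are smooth solutions of the minimal surface system
\begin{equation}\label{mss}
a^{ij}(Du)D_{ij}u=0,\qquad (a^{ij}(P))=(I+P^TP)^{-1},
\end{equation}
and $Du(X)\to0$ as $X\to0$.
\end{hypothesis}

Let $u_a$ be the average of the branches and $u_s=u-u_a$. For $Z\in\Gamma$ set
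\[
\op{ord}(Z)=\sup\{\beta: u_s(X)=O(|X-Z|^\beta)\text{ as }X\to Z\}.
\]

\begin{theorem}\label{pde thm}
Assume Hypothesis~\ref{hyp}. Suppose that $\alpha=\op{ord}(0)$ is finite and that $\op{ord}(Z)\ge\alpha$ for all $Z\in\Gamma$ near $0$. Then $\alpha=p/q$ for an integer $p>q$ not divisible by $q$, and conclusions {\rm(A)}, {\rm(B)}, {\rm(C)} hold.
\end{theorem}

Here $p$ and $q$ may have a common factor, and the sheets may cross.

\begin{remark}\label{sharp rmk}
Neither hypothesis of Theorem~\ref{main thm} can be omitted. For (b), see the examples in \cite{KW3}. Hypothesis (a) is needed even for irreducible currents; compare \cite[Remark~1.3(iii)]{KW3}. Indeed, consider the complex surface parameterized by
\[
(s,t)\mapsto(s^2,\,t^2,\,s^3+s^4t)\in\C^3 .
\]
It is area-minimizing and irreducible at $0$. Every point $(0,y,0)$ has density $4$ and branching order $3/2$, so (b) holds at $0$. Near $(0,y,0)$ with $y\ne0$, however, it consists of two $4$-disks meeting along a $2$-disk. Hence it is not a topological manifold in any neighborhood of $0$.
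\end{remark}

\begin{remark}
We do not prove that almost every branch point satisfying (a) also satisfies (b). This is closely related to the questions on frequency jumps raised in \cite{Kru,LPZ}. We also do not decide whether the condition $\op{ord}(Z)\ge\alpha$ can be dropped from Theorem~\ref{pde thm}.
\end{remark}

\subsection{Comparison with earlier work}
The closest result is due to Krummel \cite[Theorem~1.11]{Kru}. It asserts analyticity of the branch set of a two-valued stationary graph where the frequency is locally a constant half-integer. This corresponds to (A) for $q=2$; the case of frequency $3/2$ is the one quoted in \cite{KW3}. Li, Parise and Zhang \cite{LPZ} recently proved the analogous statement for $\Z_2$-harmonic spinors of frequency $1/2$. Both papers use partial Legendre transforms in the tradition of \cite{KNS}, as does \cite{KPS} for the thin obstacle problem.

Franceschini, Mazzeo and Minter \cite{FMM} obtain polyhomogeneous asymptotic expansions for the branched minimal submanifolds that they construct. Such expansions allow logarithmic terms. We know of no earlier analytic parameterization as in (B) for $n\ge3$.

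\subsection{The present work}
The proof of (A) uses no Legendre transform. We translate the solution along the branch set inside a small region, and show that the result depends analytically on the translation. This device goes back to Angenent \cite{Ang} and was applied to the thin obstacle problem in \cite{KRS}. Our linearized problem is overdetermined, because all branched modes of order below $p/q$ must vanish. This causes no difficulty, since the translated solutions already exist and only an a priori estimate is needed. The combination of unknowns in that estimate is an instance of Alinhac's good unknown \cite{Ali}.

For (B) we construct two complex conjugate functions with null differentials, which replace isothermal coordinates. In these coordinates the minimal surface system becomes a first order system with no singularity in $z$. Complex characteristic coordinates were introduced into analyticity questions by Lewy \cite{Lew}. The gauge is modeled on the double null coordinates of general relativity (see, e.g., \cite{LR}), and the integral equation used to construct it is of the kind found in \cite{NW}.

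\subsection{Organization of the paper}
Section~\ref{sec:prelim} contains notation and three elementary lemmas. Section~\ref{sec:apriori} proves the linear estimate. In Section~\ref{sec:tangential} we show that the branch set is analytic, and in Section~\ref{sec:null} we construct the null coordinates. The main theorems are proved in Section~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Write $X=(x,y)\in\C\times\R^{n-2}$, $r=|x|$, $S=\{x=0\}$ and $Q_R=\{r\le R,\ |y|\le R\}$. For $\eta\in\R^{n-2}$ we abbreviate $|X-(0,\eta)|$ to $|X-\eta|$.

Let $\mathcal C$ be the connected $q$-fold cover of $\R^n\setminus S$, with the flat metric. It has coordinates $(r,\theta,y)$, where $\theta\in\R/2\pi q\Z$, and $x^{k/q}=r^{k/q}e^{ik\theta/q}$. The part of $\mathcal C$ over $\Omega\subset\R^n$ is denoted by $\wt\Omega$. For a function $v$ on $\wt\Omega$, its average over the covering transformations is $v_a$, and $v_s=v-v_a$.

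Decreasing $\gamma$, we assume that $\gamma<1/q$. We set $\mu=\gamma/3$.

\subsection{The Laplacian on the cover}

\begin{lemma}\label{harmonic lemma}
Let $h$ be harmonic on $\wt B_1$, and either bounded or of finite energy. Then $h=\sum_{k\ge0}h_k$, where $h_k$ is harmonic, homogeneous of degree $k/q$, and polynomial in $y$. For $0<s<1$,
\begin{equation}\label{energy decay}
\int_{\wt B_s}|Dh|^2\le s^{n-2+2/q}\int_{\wt B_1}|Dh|^2 .
\end{equation}
If $|h|\le1$, then $|h_k|\le C_k|X|^{k/q}$ and $|h-\sum_{k<N}h_k|\le C_N|X|^{N/q}$.
\end{lemma}

\begin{proof}
For $j\in\Z$ let $\mathcal P_{j,d}$ be the space of functions $r^{|j|/q}e^{ij\theta/q}\,\Pi(r^2,y)$, where the polynomial $\Pi(r^2,y)$ is homogeneous of degree $d$ in $(r,y)$. The Laplacian maps $\mathcal P_{j,d}$ to $\mathcal P_{j,d-2}$. If $Y\in\mathcal P_{j,d}$ is harmonic and $l\ge1$, then $\Delta(|X|^{2l}Y)$ is a positive multiple of $|X|^{2l-2}Y$. By induction, each element of $\mathcal P_{j,d}$ is a sum of terms $|X|^{2l}Y$ with $Y\in\mathcal P_{j,d-2l}$ harmonic.

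By Fourier expansion in $\theta$ and the Stone--Weierstrass theorem, these $Y$ span a dense subspace of $L^2$ of the covered unit sphere. They are locally bounded and have locally finite energy. Their degrees lie in $q^{-1}\Z$, and each degree has finite multiplicity.

Since $S$ has zero capacity, we may integrate by parts on spheres. The coefficient of $h(\rho\,\cdot)$ along a harmonic $Y$ of degree $\lambda$ is therefore a combination of $\rho^\lambda$ and $\rho^{2-n-\lambda}$. The second is excluded, because $h$ has locally finite energy (by Caccioppoli's inequality if $h$ is bounded). This gives the expansion. It is orthogonal in $L^2$ and in energy on each $\wt B_s$, whence \eqref{energy decay}.

If $|h|\le1$, orthogonality also bounds $h_k$, and it bounds the $L^2$ mean of $h-\sum_{k<N}h_k$ on $\wt B_s$ by $s^{N/q}$. The sum over the sheets of the square of this remainder is bounded and subharmonic off $S$, hence subharmonic in $B_1$. The mean value inequality completes the proof.
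\end{proof}

\begin{lemma}\label{schauder lemma}
Let $0<\sigma\le\lambda$ with $q\lambda\notin\Z$, and let $v$ be a $C^2$ function with $|\Delta v|\le Kr^{\sigma-2}|X|^{\lambda-\sigma}$.
\begin{enumerate}
\item[{\rm(i)}] Suppose $v$ is bounded on $\wt B_1$, and set $M=K+\sup|v|$. There are functions $h_k$, $k<q\lambda$, of the type in Lemma~\ref{harmonic lemma}, such that
\[
|h_k|\le CM|X|^{k/q},\qquad \Big|v-\sum_{k<q\lambda}h_k\Big|\le CM|X|^\lambda .
\]
\item[{\rm(ii)}] Suppose $v$ is defined on $\mathcal C$, and $|X|^{-\lambda}v$ is bounded and tends to $0$ at infinity. Then $|v|\le CK|X|^\lambda$.
\end{enumerate}
Here $C=C(n,q,\sigma,\lambda)$.
\end{lemma}

\begin{proof}
Let $\rho=2^{-i}$ with $i\ge1$. Since $\Delta r^\sigma=\sigma^2r^{\sigma-2}$, the maximum principle shows that $v$ differs from its harmonic replacement in $\wt B_\rho\cap\{r>\delta\}$ by at most $K\sigma^{-2}\rho^{\lambda-\sigma}(\rho^\sigma-r^\sigma)$. Letting $\delta\to0$ along a subsequence gives a harmonic function $H_i$ on $\wt B_{2^{-i}}$ with $|v-H_i|\le CK2^{-i\lambda}$.

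Put $H_0=0$ and $d_i=H_i-H_{i-1}$, so that $|d_i|\le CM2^{-i\lambda}$ on $\wt B_{2^{-i}}$. Let $d_{i,k}$ be the homogeneous parts of $d_i$, let $N=\lceil q\lambda\rceil$, and set $h_k=\sum_id_{i,k}$ for $k<N$. By Lemma~\ref{harmonic lemma}, $|d_{i,k}|\le CM2^{-i(\lambda-k/q)}|X|^{k/q}$, which bounds $h_k$. For $2^{-l-1}\le|X|<2^{-l}$ write
\[
v-\sum_{k<N}h_k=(v-H_l)+\sum_{i\le l}\Big(d_i-\sum_{k<N}d_{i,k}\Big)-\sum_{i>l}\sum_{k<N}d_{i,k}.
\]
Since $(N-1)/q<\lambda<N/q$, Lemma~\ref{harmonic lemma} bounds both sums by geometric series of total size $CM2^{-l\lambda}$. This proves (i).

For (ii), apply (i) to $R^{-\lambda}v(RX)$, note that all the $h_k$ vanish, and let $R\to\infty$.
\end{proof}

\subsection{An implicit function lemma without surjectivity}

\begin{lemma}\label{ift lemma}
Let $\mathbb X,\mathbb Y$ be Banach spaces, and let $\mathcal F$ be a $\mathbb Y$-valued real analytic map defined near $(0,0)\in\R^d\times\mathbb X$. Suppose that $L=D_w\mathcal F(0,0)$ satisfies $\|w\|\le C_0\|Lw\|$. If $\mathcal F(\tau,w(\tau))=0$ for small $\tau$, and $w(\tau)\to w(0)=0$ as $\tau\to0$, then $w$ is real analytic near $0$.
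\end{lemma}

\begin{proof}
Write $\mathcal F=Lw+R(\tau,w)$, so that $\|R\|\le C(|\tau|+\|w\|^2)$. Then $w(\tau)=O(|\tau|)$.

Suppose $w=W_N+O(|\tau|^{N+1})$ for a polynomial $W_N$ of degree at most $N$. Then $Lw=\Pi+O(|\tau|^{N+2})$, where $\Pi$ is the Taylor polynomial of degree $N+1$ of $-R(\tau,W_N(\tau))$. The range of $L$ is closed. The image of $\Pi$ in the quotient by this range is $O(|\tau|^{N+2})$, hence zero. So $w=L^{-1}\Pi+O(|\tau|^{N+2})$.

By induction $w$ has a formal Taylor series $\widehat w$, which satisfies $L\widehat w=-R(\tau,\widehat w)$. Let $R^+$ be the convergent scalar series formed from the norms of the multilinear coefficients of $R$. By induction on the degree, $\widehat w$ is majorized by the analytic solution $\omega(\tau)$ of $\omega=C_0R^+(\tau,\omega)$, $\omega(0)=0$. Thus $\widehat w$ converges, and $\mathcal F(\tau,\widehat w(\tau))=0$. The estimate for $L$ makes $\mathcal F(\tau,\cdot)$ injective on a fixed small ball, so $w=\widehat w$.
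\end{proof}

\section{A priori estimates}\label{sec:apriori}

In this section $\alpha>1$ lies in $q^{-1}\Z\setminus\Z$, and $\varphi=\op{Re}(cx^\alpha)$ with $c\in\C^m\setminus\{0\}$. Note that $\varphi_a=0$. The norms below involve a parameter $\varepsilon\in(0,1]$. \emph{All constants are independent of $\varepsilon$.}

\subsection{Weighted spaces}
Let $\mathbf A\subset\mathcal C$ be the part over $\{1/2<r<2,\ |y|<1\}$. For $\rho>0$ and $\eta\in\R^{n-2}$ put $v_{\rho,\eta}(X)=v((0,\eta)+\rho X)$, and define
\begin{align*}
\|v\|_{k,\beta}&=\sup_{\rho,\eta}\|\rho^{-\beta}v_{\rho,\eta}\|_{C^{k,\mu}(\mathbf A)},\\
[v]_{k,\beta}&=\sup_{\rho,\eta,\rho',\eta'}\frac{\|\rho^{-\beta}v_{\rho,\eta}-(\rho')^{-\beta}v_{\rho',\eta'}\|_{C^{k,\mu}(\mathbf A)}}{(\rho+\rho'+|\eta-\eta'|)^\mu}.
\end{align*}
By a finite covering, a larger annulus gives equivalent quantities. We use the following facts.
\begin{enumerate}[itemsep=1mm]
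\item[(W1)] $[v]_{k,\beta}\le2\|v\|_{k,\beta+\mu}$, and $[vw]_{k,\beta+\beta'}\le C([v]_{k,\beta}\|w\|_{k,\beta'}+\|v\|_{k,\beta}[w]_{k,\beta'})$.
\item[(W2)] If $v=0$ outside $\wt Q_5$, then $\|v\|_{k,\beta'}\le C[v]_{k,\beta}$ for $\beta'\le\beta$. (Take $\rho'=10$.)
\item[(W3)] If $v_a=0$, then $[v]_{k+1,\beta+1}\le C[Dv]_{k,\beta}$, because $\mathbf A$ is connected.
\item[(W4)] If $[v]_{k,\beta}<\infty$, then $\rho^{-\beta}v_{\rho,\eta'}$ converges in $C^{k,\mu}(\mathbf A)$ as $(\rho,\eta')\to(0,\eta)$. Since the limit does not depend on the approach, it has the form $v^\eta=r^\beta b_\eta(\theta)$. Moreover $|v-v^\eta|\le C[v]_{k,\beta}\,r^\beta|X-\eta|^\mu$.
\end{enumerate}

For a function $w$ on $\mathcal C$ vanishing outside $\wt Q_5$, define a weak and a strong norm by
\[
|w|_*=\|w\|_{0,\mu-1},\qquad \|w\|_{\mathbb Y}=|w|_*+\varepsilon^{-1}[w_s]_{0,\alpha-2}.
\]
Let $\mathbb Y$ be the Banach space of such $w$ with finite strong norm. Let $\mathbb A$ consist of the functions $P$ on $\mathcal C$ with $DP\in\mathbb Y$, and put
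\[
|P|_{**}=\sup|P|+|DP|_*,\qquad \|P\|_{\mathbb A}=\sup|P|+\|DP\|_{\mathbb Y}.
\]
We use the same notation for vectors and matrices. Each $P\in\mathbb A$ is constant outside $\wt Q_5$. Integrating $|DP|\le Cr^{\mu-1}$ shows that $P$ is $\mu$-H\"older, with a limit on $S$ that is independent of $\theta$.

\begin{lemma}\label{algebra lemma}
For $P,P'\in\mathbb A$ and $w\in\mathbb Y$,
\begin{align*}
\|Pw\|_{\mathbb Y}&\le C\big(|P|_{**}\|w\|_{\mathbb Y}+\|P\|_{\mathbb A}|w|_*\big),\\
\|PP'\|_{\mathbb A}&\le C\big(|P|_{**}\|P'\|_{\mathbb A}+\|P\|_{\mathbb A}|P'|_{**}\big).
\end{align*}
\end{lemma}

\begin{proof}
We have $\|P\|_{0,0}+[P]_{0,0}\le C|P|_{**}$, and hence $|Pw|_*\le C|P|_{**}|w|_*$. By (W2) and (W3), $\|P_s\|_{0,\alpha-1}\le C\varepsilon\|P\|_{\mathbb A}$. Since $(Pw)_s=P_aw_s+(P_sw)_s$, (W1) and (W2) give
\[
[(Pw)_s]_{0,\alpha-2}\le C|P|_{**}[w_s]_{0,\alpha-2}+C\|P_s\|_{0,\alpha-1}\|w\|_{0,\mu-1}.
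\]
This proves the first inequality. The second follows from the Leibniz rule.
\end{proof}

\subsection{The linear estimate}
Fix an even mollifier $\phi$ supported in the unit ball of $\R^{n-2}$. Fix a smooth cutoff $\vartheta(r)$ equal to $1$ for $r\le1/2$ and to $0$ for $r\ge1$. For $\xi:\R^{n-2}\to\C$ supported in $\{|y|\le1\}$, set
\[
E\xi(x,y)=\vartheta(r)\int\xi(y-rs)\phi(s)\,ds .
\]
We regard $E\xi$ as a vector field on $\R^n$ with values in $\C\times\{0\}$. It is supported in $Q_2$. The mollification reproduces affine functions. Hence, for $\xi\in C^{1,\beta}$ with $0<\beta<1$, the field $E\xi$ is $C^{1,\beta}$ and
\begin{equation}\label{E bounds}
E\xi=\xi\ \text{ and }\ D_xE\xi=0\ \text{ on }S,\qquad |D^kE\xi|\le C_k\|\xi\|_{C^{1,\beta}}\,r^{1+\beta-k}\quad(k\ge2).
\end{equation}

Let $\mathbb X$ be the Banach space of pairs $(\xi,V)$, where $\xi\in C^{1,\mu}(\R^{n-2};\C)$ is supported in $\{|y|\le1\}$, and $V:\mathcal C\to\R^m$ vanishes outside $\wt Q_5$ and has $D^2V\in\mathbb Y$. Its norm is
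\[
\|(\xi,V)\|_{\mathbb X}=\|\xi\|_{C^{1,\mu}}+\|D^2V\|_{\mathbb Y}.
\]
This norm controls $\|DE\xi\|_{\mathbb A}+\|DV\|_{\mathbb A}$.

\begin{theorem}\label{linear thm}
For all $(\xi,V)\in\mathbb X$,
\[
\|(\xi,V)\|_{\mathbb X}\le C\,\|\Delta(V-\varepsilon D\varphi\cdot E\xi)\|_{\mathbb Y}.
\]
\end{theorem}

\begin{proof}
Let $K$ denote the norm on the right.

\noindent\textit{Step 1: The average.} We have $(D\varphi\cdot E\xi)_a=0$, so $|\Delta V_a|_*\le K$. Let $\ell$ be the affine Taylor polynomial of $V_a$ at $(0,\eta)$. Apply Lemma~\ref{schauder lemma}(ii) to $V_a-\ell$, centered at $(0,\eta)$, with $\sigma=\lambda=1+\mu$. It gives $|V_a-\ell|\le CK|X-\eta|^{1+\mu}$. Interior Schauder estimates then give $|D^2V_a|_*\le CK$.

\noindent\textit{Step 2: A pointwise estimate for the branched part.} Put $W=V_s/\varepsilon$ and $w=W-D\varphi\cdot E\xi$. Then $[\Delta w]_{0,\alpha-2}\le K$, and $[W]_{2,\alpha}<\infty$ by (W3). Since $\varphi$ is harmonic and independent of $y$, \eqref{E bounds} gives
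\begin{equation}\label{good term}
\|\Delta(D\varphi\cdot E\xi)\|_{0,\alpha-2+\mu}\le C\|\xi\|_{C^{1,\mu}}.
\end{equation}
In particular $(\Delta w)^\eta=\Delta(W^\eta)$, in the notation of (W4).

Write $W^\eta=r^\alpha b_\eta(\theta)$. Let $\ell_\eta(y)$ be the affine Taylor polynomial of $\xi$ at $\eta$, and set $w_\eta=W^\eta-D\varphi\cdot\ell_\eta$. The function $D\varphi\cdot\ell_\eta$ is harmonic, so (W4) gives
\[
|\Delta(w-w_\eta)|=|\Delta w-(\Delta w)^\eta|\le CKr^{\alpha-2}|X-\eta|^\mu .
\]
The difference $w-w_\eta$ is $O(|X-\eta|^{\alpha+\mu})$, and it is $O(|X|^\alpha)$ at infinity. Lemma~\ref{schauder lemma}(ii), with $\sigma=\alpha$ and $\lambda=\alpha+\mu$, yields
\begin{equation}\label{pointwise}
|w-w_\eta|\le CK|X-\eta|^{\alpha+\mu}.
\end{equation}

\noindent\textit{Step 3: Separating the two unknowns.} Let $d=|\eta-\eta'|>0$. By \eqref{pointwise}, for $r\le2d$ and $|y-\eta|\le d$,
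\[
\Big|r^\alpha(b_\eta-b_{\eta'})(\theta)-\alpha r^{\alpha-1}\op{Re}\big(ce^{i(\alpha-1)\theta}(\ell_\eta-\ell_{\eta'})(y)\big)\Big|\le CKd^{\alpha+\mu}.
\]
The two terms have different degrees in $r$, so evaluating at $r=d$ and $r=2d$ bounds each separately. Also $c\ne0$, and $e^{i(\alpha-1)\theta}$ ranges over the unit circle. Therefore
\[
|b_\eta-b_{\eta'}|\le CKd^\mu,\qquad \sup_{|y-\eta|\le d}|\ell_\eta-\ell_{\eta'}|\le CKd^{1+\mu}.
\]
The second bound gives $|D\xi(\eta)-D\xi(\eta')|\le CKd^\mu$, so $\|\xi\|_{C^{1,\mu}}\le CK$.

Now \eqref{pointwise} gives $|W-W^\eta|\le CK|X-\eta|^{\alpha+\mu}$. With the bound on $b_\eta-b_{\eta'}$, this shows that
\[
|\rho^{-\alpha}W_{\rho,\eta}-(\rho')^{-\alpha}W_{\rho',\eta'}|\le CK(\rho+\rho'+|\eta-\eta'|)^\mu
\]
on a fixed annulus larger than $\mathbf A$. By \eqref{good term} and (W1), $[\Delta W]_{0,\alpha-2}\le CK$. Interior Schauder estimates for the displayed difference give $[W]_{2,\alpha}\le CK$. Together with (W2) and Step~1, this proves the theorem.
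\end{proof}

\section{Analyticity of the branch set}\label{sec:tangential}

From now until the end of Section~\ref{sec:null} we assume the hypotheses of Theorem~\ref{pde thm}. Constants may depend on $u$.

\subsection{Uniform asymptotics}
An \emph{extension} of $g$ is a $\C$-valued $C^1$ function $G$ near $0\in\R^n$, smooth off $S$, such that $G(0,y)=g(y)$, $DG(0)=0$ and $|D^kG|\le C_kr^{1+\gamma-k}$ for $k\ge2$. One exists, by \eqref{E bounds} applied to a cutoff of $g$.

The map $\Phi(x,y)=(x+G(x,y),y)$ is a local diffeomorphism taking $S$ to $\Gamma$. Near $0$ we have $|G-g(y)|\le r/2$. So $U=u\circ\Phi$ is naturally a function on $\mathcal C$ near $0$.

We call a function $U$ on the cover \emph{admissible} if
\begin{align}
&|U|+|DU|\le C,\qquad |D^kU|\le C_kr^{1+\gamma-k}\quad(k\ge2),\label{adm1}\\
&|D^kU_s|\le C_kr^{\alpha-k}\quad(k\ge0),\label{adm2}\\
&|U_s-r^\alpha b_\eta(\theta)|\le C|X-\eta|^{\alpha+\gamma}\quad\text{for each $\eta$ and some function $b_\eta$}.\label{adm3}
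\end{align}
Evaluating \eqref{adm3} at $r=|\eta-\eta'|$ shows that $|b_\eta-b_{\eta'}|\le C|\eta-\eta'|^\gamma$. By \eqref{adm2}, the $b_\eta$ are uniformly bounded in every $C^k$.

\begin{lemma}\label{initial lemma}
We have $\alpha>1$ and $\alpha\in q^{-1}\Z\setminus\Z$. For any extension $G$, the function $U$ is admissible near $0$, and $r^\alpha b_0(\theta)=\varphi=\op{Re}(cx^\alpha)$ with $c\ne0$.
\end{lemma}

\begin{proof}
\textit{Step 1: Proof of \eqref{adm1}.} Differentiate the minimal surface system in divergence form and change variables by $\Phi$. This shows that $P=(Du)\circ\Phi$ solves a linear system in divergence form whose coefficients tend to those of the Laplacian at $0$. Since $P$ is bounded, Caccioppoli's inequality with logarithmic cutoffs around $S$ gives $DP\in L^2$ near $0$.

Compare $P$ with its harmonic replacement in $\wt B_\rho(0,\eta)$ and use \eqref{energy decay}. For any $\delta>0$, all small $\rho$ and $|\eta|$, and $0<s<1$, we get
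\[
\int_{\wt B_{s\rho}(0,\eta)}|DP|^2\le C\big(s^{n-2+2/q}+\delta\big)\int_{\wt B_\rho(0,\eta)}|DP|^2 .
\]
Since $\gamma<1/q$, iteration gives $\int_{\wt B_\rho(0,\eta)}|DP|^2\le C\rho^{n-2+2\gamma}$. Now apply the interior estimates for solutions of \eqref{mss} with small gradient, on balls of radius comparable to $r$. They give \eqref{adm1}.

\noindent\textit{Step 2: An equation for $v=U_s$.} The average-free part of \eqref{mss} is
\[
a^{ij}(Du_a)D_{ij}u_s=-\big((a^{ij}(Du)-a^{ij}(Du_a))D_{ij}u\big)_s .
\]
After changing variables, the $q$-tuple of branches of $v$ therefore solves a linear system $m^{ij}D_{ij}v=B\cdot Dv$. Here the $m^{ij}$ are single-valued scalar $C^{0,\gamma}$ functions with $m^{ij}(0)=\delta^{ij}$, and
\[
|D^{k+1}m^{ij}|+|D^kB|\le C_kr^{\gamma-1-k}\qquad(k\ge0).
\]
By interior estimates, a bound $|v|\le Cr^\beta$ implies $|D^kv|\le C_kr^{\beta-k}$.

\noindent\textit{Step 3: Iteration.} The bound $|v|\le Cr^\beta$ holds near $0$ with $\beta=1$, so $\alpha\ge1$. Suppose it holds for some $\beta\in[1,\alpha]$.

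For small $\eta$, let $L_\eta$ be the lower triangular Cholesky factor of $(m^{ij}(0,\eta))$. It is close to $I$ and preserves $S$, so it lifts to $\mathcal C$. By Step~2, the function $v((0,\eta)+L_\eta X)$ has Laplacian bounded by $Cr^{\beta-2}|X|^\gamma$. Apply Lemma~\ref{schauder lemma}(i) with $\sigma=\beta$ and with $\lambda\in[\beta+\gamma/2,\beta+\gamma]$ such that $q\lambda\notin\Z$.

All the homogeneous terms of degree less than $\alpha$ vanish, because $\op{ord}\ge\alpha$ at $\Phi(0,\eta)$. Hence $|v|\le C|X-\eta|^{\min\{\lambda,\alpha\}}$, uniformly in $\eta$. Taking $\eta=y$ improves $\beta$ to $\min\{\lambda,\alpha\}$. After finitely many steps we reach $\beta=\alpha$, which gives \eqref{adm2}.

Apply the argument once more, with $\beta=\alpha$. Since $\op{ord}(0)=\alpha$, the expansion at $\eta=0$ has a nonzero term of degree $\alpha$. Thus $q\alpha\in\Z$, and we may take $\lambda=\alpha+\gamma$. At each $\eta$ only the term of degree $\alpha$ is then present. By scaling it is bounded by $Cr^\alpha$. It is polynomial in $y$, so it is independent of $y$. This proves \eqref{adm3}.

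At $\eta=0$ we have $L_0=I$, so this term is $\op{Re}(cx^\alpha)$. It is nonzero and average-free, so $\alpha\notin\Z$.
\end{proof}

\begin{lemma}\label{interpolation lemma}
Let $V$ vanish outside $\wt Q_5$. If $V$ satisfies \eqref{adm1}, then $|D^2V|_*\le C(\sup|DV|)^{1/3}$. If $V$ satisfies \eqref{adm2} and \eqref{adm3}, then $[V_s]_{2,\alpha}\le C(\sup r^{-\alpha}|V_s|)^{1/3}$. The constants depend on $V$ only through the constants in these conditions.
\end{lemma}

\begin{proof}
For the first claim we need only consider $\rho\le10$. On $\mathbf A$, the function $(DV)_{\rho,\eta}-DV(0,\eta)$ has $C^0$ norm at most $2\sup|DV|$ and $C^3$ norm at most $C\rho^{3\mu}$. By interpolation its $C^2$ norm is at most $C(\sup|DV|)^{1/3}\rho^{2\mu}$.

For the second claim put $\delta=\sup r^{-\alpha}|V_s|$ and $d=\rho+\rho'+|\eta-\eta'|$. The difference in the definition of $[V_s]_{2,\alpha}$ is bounded in $C^9(\mathbf A)$. Its $C^0$ norm is at most $C\min\{\delta,d^{3\mu}\}$. So its $C^3$ norm is at most $C\min\{\delta,d^{3\mu}\}^{2/3}\le C\delta^{1/3}d^\mu$.
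\end{proof}

\subsection{The linearized equation}
For a diffeomorphism $\Phi$ and a function $U$ on the cover, put $J=D\Phi$ and $P=DU\,J^{-1}$, and define
\[
\mathcal M(\Phi,U)=a^{ij}(P)\,D_kP_i\,(J^{-1})_{kj},
\]
where $P_i$ is the $i^{\rm th}$ column of $P$. This is the left side of \eqref{mss} for $U\circ\Phi^{-1}$, evaluated at $\Phi$. In particular
\begin{equation}\label{invariance}
\mathcal M(\Phi\circ\Psi,U\circ\Psi)=\mathcal M(\Phi,U)\circ\Psi .
\end{equation}

Fix an extension $G$, and a smooth cutoff $\omega$ supported in $Q_5$ and equal to $1$ on $Q_4$. For small $\lambda>0$ set
\[
\varepsilon=\lambda^{\alpha-1},\qquad \Phi_0(X)=X+\omega(X)\lambda^{-1}(G(\lambda X),0),\qquad U_0(X)=\omega(X)\lambda^{-1}U(\lambda X).
\]
Then $\Phi_0$ is a diffeomorphism of $\R^n$, and $\mathcal M(\Phi_0,U_0)=0$ on $\wt Q_4$. Write $J_0=D\Phi_0$ and $P_0=DU_0\,J_0^{-1}$.

\begin{lemma}\label{linearization lemma}
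For $\lambda$ sufficiently small, $\mathcal M$ is a $\mathbb Y$-valued real analytic function of $(D\Phi,DU)$ in an $\mathbb A$-neighborhood of $(D\Phi_0,DU_0)$. The derivative
\[
L(\xi,V)=\frac{d}{ds}\Big|_{s=0}\mathcal M(\Phi_0+sE\xi,\,U_0+sV)
\]
satisfies $\|(\xi,V)\|_{\mathbb X}\le C\|L(\xi,V)\|_{\mathbb Y}$.
\end{lemma}

\begin{proof}
Apply the first part of Lemma~\ref{interpolation lemma} to $\Phi_0-\op{id}$ and to $U_0$, whose gradients are $O(\lambda^\gamma)$. Apply the second part to $\varepsilon^{-1}(U_0)_s-\omega\varphi$, which is $O(\lambda^\gamma r^\alpha)$. The required constants are uniform in $\lambda$. Using also Lemma~\ref{algebra lemma}, we find that as $\lambda\to0$,
\begin{equation}\label{small}
\|J_0-I\|_{\mathbb A}+|P_0|_{**}+\|P_0-\varepsilon D(\omega\varphi)\|_{\mathbb A}\to0,\qquad \|P_0\|_{\mathbb A}\le C.
\end{equation}
By Lemma~\ref{algebra lemma}, the product of an entry of $P_0$ with an entry of $P_0$ or of $DP_0$ therefore has strong norm $o(1)$. In particular $J^{-1}$ and $(I+P^TP)^{-1}$ are given by convergent Neumann series near the base point. This proves analyticity.

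Put $\Xi=E\xi$. The variations of $J^{-1}$ and $P$ are
\[
-J_0^{-1}D\Xi\,J_0^{-1}\qquad\text{and}\qquad \dot P=(DV-P_0D\Xi)J_0^{-1}.
\]
Both have $\mathbb A$-norm at most $C\|(\xi,V)\|_{\mathbb X}$. Each term of $L$ involving $a^{ij}(P_0)-\delta^{ij}$, or the variation of $a^{ij}$, contains one of the small products above. In the remaining terms, \eqref{small} lets us replace $J_0$ by $I$ and $P_0$ by $\varepsilon D(\omega\varphi)$. Note that $\omega=1$ on $\op{spt}\Xi$. Up to an error of norm $o(1)\|(\xi,V)\|_{\mathbb X}$, the derivative $L(\xi,V)$ thus equals
\[
\Delta V-\varepsilon D_i(D_l\varphi\,D_i\Xi^l)-\varepsilon D_{il}\varphi\,D_i\Xi^l=\Delta(V-\varepsilon D\varphi\cdot\Xi).
\]
Theorem~\ref{linear thm} completes the proof.
\end{proof}

Fix such a $\lambda$, and replace $u$, $f$ and $g$ by their rescalings. This does not affect the conclusions of Theorem~\ref{pde thm}.

\subsection{Analytic dependence on parameters}
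A \emph{deformation} is a family $\Psi_\tau$, for small $\tau\in\R^d$, of $C^1$ diffeomorphisms of $\R^n$ with the following properties. Each $\Psi_\tau$ preserves $S$, is smooth off $S$, and equals the identity outside $Q_2$. Moreover $\Psi_\tau\to\Psi_0=\op{id}$ in $C^1$ as $\tau\to0$, and $|D^k\Psi_\tau|\le C_kr^{1+\gamma-k}$ for $k\ge2$, uniformly in $\tau$.

We lift $\Psi_\tau$ to $\mathcal C$ so that it is the identity outside $\wt Q_2$. The lift commutes with the covering transformations.

\begin{theorem}\label{parameter thm}
Let $\Psi_\tau$ be a deformation, and suppose that $\Phi_0\circ\Psi_\tau=\Phi_\tau+E\xi_\tau$, where:
\begin{enumerate}
\item[{\rm(i)}] $\tau\mapsto\Phi_\tau-\Phi_0$ is real analytic, with values in the $C^3$ maps supported in $Q_2$;
\item[{\rm(ii)}] $\xi_\tau$ is supported in $\{|y|\le1\}$, and $\xi_\tau\to\xi_0=0$ in $C^{1,\mu}$ as $\tau\to0$.
\end{enumerate}
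Put $V_\tau=U_0\circ\Psi_\tau-U_0$. Then $(\xi_\tau,V_\tau)\in\mathbb X$ and $P_0\circ\Psi_\tau\in\mathbb A$ are real analytic functions of $\tau$ near $0$.
\end{theorem}

\begin{proof}
By the chain rule, $U_0\circ\Psi_\tau$ satisfies \eqref{adm1} and \eqref{adm2} uniformly in $\tau$. The $x$-component of $\Psi_\tau$ vanishes on $S$. It therefore equals $Mx+O(r|X-\eta|^\gamma)$, where $M$ is its $x$-derivative at $(0,\eta)$. So \eqref{adm3} also holds uniformly: the leading term at $(0,\eta)$ is that of $U_0$ at $\Psi_\tau(0,\eta)$, composed with $M$.

Since $DU_0$ is H\"older continuous, $\sup|DV_\tau|\to0$. Since $r^{-\alpha}(U_0)_s$ is bounded and uniformly continuous in $(r,\theta,y)$, also $\sup r^{-\alpha}|(V_\tau)_s|\to0$. By Lemma~\ref{interpolation lemma}, $(\xi_\tau,V_\tau)\to0$ in $\mathbb X$.

Define
\[
\mathcal F(\tau,\xi,V)=\mathcal M(\Phi_\tau+E\xi,\,U_0+V)-\mathcal M(\Phi_0,U_0).
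\]
The function $\mathcal M(\Phi_0,U_0)$ vanishes on $\wt Q_4$, and $\Psi_\tau$ is the identity outside $\wt Q_2$. So \eqref{invariance} gives $\mathcal F(\tau,\xi_\tau,V_\tau)=0$. By Lemmas~\ref{linearization lemma} and~\ref{ift lemma}, $(\xi_\tau,V_\tau)$ is analytic in $\tau$. Finally,
\[
P_0\circ\Psi_\tau=D(U_0+V_\tau)\,\big(D(\Phi_\tau+E\xi_\tau)\big)^{-1}.\qedhere
\]
\end{proof}

Fix a smooth cutoff $\chi$ supported in $Q_1$ and equal to $1$ on $Q_{1/2}$.

\begin{corollary}\label{g cor}
The function $g$ is real analytic near $0$.
\end{corollary}

\begin{proof}
For $\tau\in\R^{n-2}$ put $\Phi_\tau=\Phi_0+(0,\tau\chi)$ and $\xi_\tau(y)=g(y+\tau\chi(0,y))-g(y)$. The functions $\xi_\tau$ are bounded in $C^{1,\gamma}$ and tend to $0$ uniformly. Hence they tend to $0$ in $C^{1,\mu}$. On $S$ we have
\[
(\Phi_\tau+E\xi_\tau)(0,y)=\Phi_0(0,y+\tau\chi(0,y)).
\]
Together with \eqref{E bounds}, this shows that $\Psi_\tau=\Phi_0^{-1}\circ(\Phi_\tau+E\xi_\tau)$ is a deformation. By Theorem~\ref{parameter thm}, $g(\tau)=\xi_\tau(0)$ is analytic.
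\end{proof}

Next we continue the solution into the complex domain. For $\delta,\varrho\in(0,1/10)$ let
\[
\mathcal T(\delta,\varrho)=\{(t,\tilde t,y)\in\C\times\C\times\C^{n-2}:\ |\tilde t-\bar t|<\delta,\ |e^t|<\varrho,\ |e^{\tilde t}|<\varrho,\ |y|<\varrho\}.
\]
Write $x=e^t$ and $\tilde x=e^{\tilde t}$. We call a function on this tube \emph{periodic} if it is invariant under $(t,\tilde t)\mapsto(t+2\pi iq,\tilde t-2\pi iq)$. The real points are those with $\tilde t=\bar t$ and $y$ real. Modulo the period they are points of $\mathcal C$, with $t=\log r+i\theta$.

\begin{corollary}\label{tube cor}
The map $F=(g(y)+x,\,y,\,f(x^{1/q},y))$ extends to a bounded periodic holomorphic map on some $\mathcal T(\delta,\varrho)$. Its Jacobian with respect to $(x,\tilde x,y)$ is $\Lambda(y)+O(|x|^\mu)$. Here $\Lambda$ is holomorphic, and $\Lambda(0)$ is the Jacobian of the complexified inclusion $\R^n\subset\R^{n+m}$.
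\end{corollary}

\begin{proof}
By Corollary~\ref{g cor}, $G(x,y)=g(y)$ is an extension. Repeat the construction above with this $G$, taking $\lambda$ so small that the rescaled $g$ is analytic on $\{|y|<6\}$. Now $U_0=f(x^{1/q},y)$ on $\wt Q_4$. For $\tau=(\tau_1,\tau_2,\tau')\in\R\times\R\times\R^{n-2}$ let
\[
\Psi_\tau(x,y)=\big(e^{(\tau_1+i\tau_2)\chi}x,\ y+\tau'\chi\big),\qquad \Phi_\tau=\Phi_0\circ\Psi_\tau,\qquad \xi_\tau=0 .
\]
Theorem~\ref{parameter thm} applies.

On $\wt Q_{1/2}$, the map $\Psi_\tau$ is translation by $\tau$ in the variables $(\log r,\theta,y)$. Evaluate the power series of $U_0\circ\Psi_\tau$ and $P_0\circ\Psi_\tau$ at the points $(x,0)$ with $0<r<1/2$. This gives uniformly bounded holomorphic extensions of $U_0$ and $P_0$ to complex balls of a fixed radius in these variables. They agree on overlaps, so they define extensions to a tube.

Each coefficient $P'$ of the series of $P_0\circ\Psi_\tau$ satisfies $|P'(x,0)-P'(0,0)|\le C\|P'\|_{\mathbb A}r^\mu$. At the origin the series sums to $P_0(0,\tau')$. Hence $P_0(0,y)$ extends holomorphically, and $P_0=P_0(0,y)+O(|x|^\mu)$ on the tube. The claim follows, since $DF=(J_0,P_0J_0)$, $Dg(0)=0$ and $P_0(0,0)=0$.
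\end{proof}

\section{Null coordinates}\label{sec:null}

Dot products in $\C^{n+m}$ are complex bilinear in this section. The holomorphic metric $\mathfrak g=dF\cdot dF$ is close to $dx\,d\tilde x+dy\cdot dy$ when $\varrho$ is small. We shall change coordinates so that $dx$ and $d\tilde x$ become null.

\subsection{A Hamilton--Jacobi equation}

\begin{lemma}\label{HJ lemma}
Let $K(t,\tilde t,y,\mathsf p)$ be holomorphic and periodic on $\mathcal T(\delta,\varrho)\times\{\mathsf p\in\C^{n-2}:|\mathsf p|<1\}$, with $|K|\le C|e^t|^\mu$. For every sufficiently small $\varrho'$ there is a periodic holomorphic function $w(\sigma,\tilde t,y)$ on $\mathcal T(\delta/2,\varrho')$ such that
\begin{equation}\label{HJ}
\partial_{\tilde t}w=K(\sigma+w,\tilde t,y,\partial_yw),\qquad |w|\le C(\varrho')^\mu .
\end{equation}
The constant is independent of $\varrho'$.
\end{lemma}

\begin{proof}
The characteristic system for $Z=(w,Y,\mathsf p)$ is
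\begin{equation}\label{char}
\frac{dZ}{d\tilde t}=\mathcal V(\sigma,\tilde t,Z):=\big(K-\mathsf p\cdot K_{\mathsf p},\ -K_{\mathsf p},\ K_y+\mathsf pK_t\big),
\end{equation}
with $K$ and its derivatives evaluated at $(\sigma+w,\tilde t,Y,\mathsf p)$. Let $\eta\in\C^{n-2}$, $|\eta|<\varrho/4$, be a parameter. For $Z$ in a small fixed ball about $(0,\eta,0)$, Cauchy estimates bound $\mathcal V$ and $D_Z\mathcal V$ by $C|e^\sigma|^\mu$. For a family of solutions depending on $\eta$, direct differentiation gives
\begin{equation}\label{contact}
\frac{d\beta_j}{d\tilde t}=K_t\,\beta_j,\qquad\text{where }\ \beta_j=\partial_{\eta_j}w-\mathsf p\cdot\partial_{\eta_j}Y .
\end{equation}

\noindent\textit{Step 1: Initial values on $\tilde t=\bar\sigma$.} Put $z=e^{\sigma/q}$ and $\mathbb D=\{|z|^q<\varrho'\}$. For a bounded continuous function $Z$ on $\C$, consider the equation
\begin{equation}\label{cauchy}
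Z(z)=(0,\eta,0)+\frac1\pi\int_{\mathbb D}\frac{q\,\mathcal V(\sigma',\overline{\sigma'},Z(z'))}{\overline{z'}\,(z-z')}\,d\mathcal L^2(z'),\qquad \sigma'=q\log z'.
\end{equation}
The integrand is well defined by periodicity, and
\begin{equation}\label{kernel}
\sup_{z\in\C}\int_{\mathbb D}\frac{|z'|^{q\mu-1}}{|z-z'|}\,d\mathcal L^2(z')\le C(\varrho')^\mu .
\end{equation}
For small $\varrho'$, the contraction principle gives a solution $Z=(0,\eta,0)+O((\varrho')^\mu)$. It is holomorphic in $\eta$ and tends to $(0,\eta,0)$ as $z\to\infty$. It lies in $W^{1,s}_{\rm loc}(\C)$ for some $s>2$, and it is smooth on $\mathbb D\setminus\{0\}$. It satisfies $\partial_{\bar z}Z=\mathbf 1_{\mathbb D}\,q\bar z^{-1}\mathcal V$. On $\mathbb D\setminus\{0\}$ this says
\begin{equation}\label{dbar}
\partial_{\bar\sigma}Z=\mathcal V(\sigma,\bar\sigma,Z).
\end{equation}

The computation behind \eqref{contact} gives $\partial_{\bar z}\beta_j=\mathbf 1_{\mathbb D}\,q\bar z^{-1}K_t\beta_j$ on $\C$. Also $\beta_j\to0$ at infinity. By Liouville's theorem, $\beta_j$ is the Cauchy transform of the right side. Then \eqref{kernel} gives $\sup|\beta_j|\le C(\varrho')^\mu\sup|\beta_j|$, so $\beta_j=0$.

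\noindent\textit{Step 2: The characteristic flow.} Let $\widehat Z(\sigma,\tilde t,\eta)=(\widehat w,\widehat Y,\widehat{\mathsf p})$ solve \eqref{char}, with $\widehat Z=Z$ at $\tilde t=\bar\sigma$. Since $\mathcal V$ is small, $\widehat Z$ exists for $|\tilde t-\bar\sigma|<\delta/2$ and equals $(0,\eta,0)+O((\varrho')^\mu)$. It is periodic, smooth in $\sigma$, and holomorphic in $(\tilde t,\eta)$.

The derivative $\partial_{\bar\sigma}\widehat Z$ solves a homogeneous linear differential equation in $\tilde t$. At $\tilde t=\bar\sigma$ it equals $\partial_{\bar\sigma}Z-\mathcal V$, which is zero by \eqref{dbar}. So $\widehat Z$ is holomorphic in $\sigma$ too. By \eqref{contact}, the $\beta_j$ remain zero along the flow.

The map $\eta\mapsto\widehat Y$ is close to the identity, so we may define $w$ by $w(\sigma,\tilde t,\widehat Y)=\widehat w$. Then $\beta_j=0$ says that $\partial_yw=\widehat{\mathsf p}$. Consequently
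\[
\partial_{\tilde t}w=\partial_{\tilde t}\widehat w-\widehat{\mathsf p}\cdot\partial_{\tilde t}\widehat Y=K.\qedhere
\]
\end{proof}

\subsection{Construction of the coordinates}
For a holomorphic function $b$ on a tube, put $b^*(t,\tilde t,y)=\overline{b(\bar{\tilde t},\bar t,\bar y)}$. A \emph{small change of coordinates} is a map
\[
(t,\tilde t,y)\mapsto(t+b,\ \tilde t+b^*,\ y),
\]
where $b$ is periodic and holomorphic on $\mathcal T(\delta,\varrho)$ and $\delta^{-1}\sup|b|$ is small. By Cauchy estimates and the contraction principle, it has an inverse of the same form on $\mathcal T(\delta/2,\varrho/2)$. Both maps preserve real points. In the variables $(x,\tilde x,y)$, the Jacobian of the inverse is $I+O(\delta^{-1}\sup|b|)$.

\begin{lemma}\label{null lemma}
After two arbitrarily small changes of coordinates, on a smaller tube, the covectors $dx$ and $d\tilde x$ are null for $\mathfrak g$.
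\end{lemma}

\begin{proof}
By Corollary~\ref{tube cor}, $\mathfrak g=\mathfrak g_0(y)+O(|x|^\mu)$ with $\mathfrak g_0(0)=dx\,d\tilde x+dy\cdot dy$. By the implicit function theorem there is a holomorphic function $\kappa(y)$, with $\kappa(0)=0$, such that $dx+\kappa\,d\tilde x$ is null for $\mathfrak g_0(y)$. Replace $x$ by $x+\kappa(y)\tilde x$; that is, take $b=\log(1+\kappa\tilde x/x)$. This is as small as we wish after decreasing $\varrho$. In the new coordinates, $\mathfrak g^{-1}(dx,dx)=O(|x|^\mu)$.

For $|\mathsf p|<1$, the condition that $dx-k\,d\tilde x-x\,\mathsf p\cdot dy$ be null is a quadratic equation for $k$. Its constant term is $O(|x|^\mu)$, its linear coefficient is close to $-4$, and its leading coefficient is small. So it has a holomorphic periodic root $k=O(|x|^\mu)$. Put $K=(\tilde x/x)k$. Dividing the covector by $x$ shows that $dt-K\,d\tilde t-\mathsf p\cdot dy$ is null.

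Let $w$ be given by Lemma~\ref{HJ lemma}. Solve $t=\sigma+w(\sigma,\tilde t,y)$ for $\sigma=t+b(t,\tilde t,y)$. Then $b=O((\varrho')^\mu)$. By \eqref{HJ}, $d\sigma$ is a multiple of $dt-K\,d\tilde t-\partial_yw\cdot dy$, so it is null. Since $F^*=F$, the differential of $\sigma^*=\tilde t+b^*$ is null as well. Use $(\sigma,\sigma^*,y)$ as the new $(t,\tilde t,y)$.
\end{proof}

\subsection{The equation in null coordinates}
We now regard $F$ as a function of the coordinates of Lemma~\ref{null lemma}. Its Jacobian is uniformly as close to $\Lambda(0)$ as we wish. Its $y$-components are still equal to $y$.

\begin{theorem}\label{regular thm}
The restrictions of $F$, $\partial_xF$ and $\partial_{y_j}F$ to $t=q\log z$, $\tilde t=\bar t$ extend real analytically in $(z,y)$ across $z=0$.
\end{theorem}

\begin{proof}
\textit{Step 1: A first order system.} Write $\partial_j=\partial_{y_j}$ and $e_j=\partial_jF$, and let $(e^{jk})$ be the inverse of $(e_j\cdot e_k)$. Let $\mathcal N$ and $\wt{\mathcal N}$ be the $\mathfrak g$-orthogonal projections of $\partial_x$ and $\partial_{\tilde x}$ onto the orthogonal complement of the $\partial_j$. Put $N=\mathcal NF$ and $\wt N=\wt{\mathcal N}F$. If $N^j$ and $\wt N^j$ denote the $y_j$-components of these vectors, then
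\[
\mathcal N=\partial_x+N^j\partial_j,\qquad \wt{\mathcal N}=\partial_{\tilde x}+\wt N^j\partial_j .
\]
In particular, all brackets among $\mathcal N$, $\wt{\mathcal N}$ and the $\partial_j$ lie in the span of the $\partial_j$.

The gradient of $\tilde x$ is orthogonal to the $\partial_j$. It is annihilated by $d\tilde x$, because $d\tilde x$ is null. So it is a nonzero multiple of $\mathcal N$, and $\mathcal N$ is null. The same holds for $\wt{\mathcal N}$. Thus
\[
N\cdot N=\wt N\cdot\wt N=N\cdot e_j=\wt N\cdot e_j=0,
\]
and $N\cdot\wt N$ is close to $1/2$. The normal projection is
\[
v^\perp=v-e^{jk}(v\cdot e_j)e_k-\frac{(v\cdot\wt N)N+(v\cdot N)\wt N}{N\cdot\wt N}.
\]

We compute $\wt{\mathcal N}N$. The mean curvature vanishes at real points, hence on the whole tube. This means that
\[
2(\wt{\mathcal N}N)^\perp+(N\cdot\wt N)\,e^{jk}(\partial_je_k)^\perp=0 .
\]
The tangential part is determined by
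\begin{align*}
\wt{\mathcal N}N\cdot N&=0,\\
\wt{\mathcal N}N\cdot\wt N&=\big(\mathcal N\wt N+[\wt{\mathcal N},\mathcal N]F\big)\cdot\wt N=0,\\
\wt{\mathcal N}N\cdot e_j&=-N\cdot\big(\partial_j\wt N+[\wt{\mathcal N},\partial_j]F\big)=-N\cdot\partial_j\wt N .
\end{align*}
Therefore
\begin{align*}
\partial_{\tilde x}N&=-\wt N^j\partial_jN-e^{jk}(N\cdot\partial_j\wt N)\,e_k-\tfrac12(N\cdot\wt N)\,e^{jk}(\partial_je_k)^\perp,\\
\partial_{\tilde x}F&=\wt N-\wt N^je_j,\\
\partial_{\tilde x}e_k&=\partial_k(\wt N-\wt N^je_j).
\end{align*}
Interchanging $N$ and $\wt N$ on the right of the first equation gives $\partial_x\wt N$.

Put $W_1=(F,e_1,\dots,e_{n-2},N)$, $W_2=\wt N$ and $W=(W_1,W_2)$. Restrict to $t=q\log z$, $\tilde t=\bar t$, \emph{keeping $y$ complex}. For $z\neq0$ we obtain
\begin{equation}\label{system}
\partial_{\bar z}W_1=q\bar z^{\,q-1}R_1(W,\partial_yW),\qquad \partial_zW_2=qz^{q-1}R_2(W,\partial_yW).
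\end{equation}
Here $R_1,R_2$ are affine in $\partial_yW$. Their coefficients are rational functions of $W$ with no poles near the closure of the range of $W$.

\noindent\textit{Step 2: Smoothness.} The function $W$ is bounded and holomorphic in $y$. On a smaller $y$-ball, the right sides of \eqref{system} are therefore bounded. Since $W$ is bounded, \eqref{system} holds across $z=0$ in the sense of distributions, for each fixed $y$.

Interior estimates for $\partial_z$ and $\partial_{\bar z}$ give $W(\cdot,y)\in W^{1,s}_{\rm loc}$ for all $s<\infty$, locally uniformly in $y$. By Cauchy's formula, the same is true of all $y$-derivatives. So the right sides of \eqref{system} lie in $W^{1,s}_{\rm loc}$. Iterating shows that $W$ is smooth.

\noindent\textit{Step 3: Analyticity.} Differentiate \eqref{system} and use $\partial_{\bar y_j}W=0$ to get
\begin{align*}
\Big(\partial_z\partial_{\bar z}+\sum_j\partial_{y_j}\partial_{\bar y_j}\Big)W_1&=q\bar z^{\,q-1}\,\partial_z\big(R_1(W,\partial_yW)\big),\\
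\Big(\partial_z\partial_{\bar z}+\sum_j\partial_{y_j}\partial_{\bar y_j}\Big)W_2&=qz^{q-1}\,\partial_{\bar z}\big(R_2(W,\partial_yW)\big).
\end{align*}
This is a real analytic quasilinear system in $2n-2$ real variables. Since $q\ge2$, its principal part at $z=0$ is one quarter of the Laplacian. It is therefore elliptic near the origin. Smooth solutions of analytic elliptic systems are real analytic \cite{Mor}, so $W$ is real analytic. So is $\partial_xF=N-N^je_j$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{pde thm}]
The assertion about $\alpha$ is in Lemma~\ref{initial lemma}.

Let $\mathbf F(z,y)$ be the analytic map given by Theorem~\ref{regular thm}, with $y$ real. At real points, the original coordinate $t$ equals $q\log z+b$, where $b$ is periodic and is small together with its $\theta$-derivative. Set $\zeta=ze^{b/q}$ and $\zeta(0,y)=0$. The inverse change of coordinates has the same form. So $(z,y)\mapsto(\zeta,y)$ is a homeomorphism between neighborhoods of $0$, and $\mathbf F=(g(y)+\zeta^q,y,f(\zeta,y))$.

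We have $\partial_z\mathbf F=qz^{q-1}\partial_xF$, and $\partial_xF$ is analytic in $(z,y)$. So the Taylor series of $\mathbf F$ contains no term $z^j\bar z^k$ with $0<j<q$. Since $\mathbf F$ is real, it contains none with $0<k<q$. This is \eqref{weierstrass}, with $\mathbf a(0,y)=2\partial_xF|_{z=0}$. The vectors listed in (B) are independent because the Jacobian of $F$ is close to $\Lambda(0)$. This proves (B).

These vectors span the tangent plane at $\mathbf F(0,y)=(g(y),y,f(0,y))$, so (A) follows.

For (C), write $z=\rho e^{i\theta}$. By \eqref{weierstrass}, $e^b=(\zeta/z)^q$ is analytic in $(\rho,\theta,y)$ across $\rho=0$. Hence so is $b$. In polar coordinates, the map $z\mapsto\zeta$ is
\[
(\rho,\theta,y)\mapsto\big(\rho\,e^{\op{Re}b/q},\ \theta+\op{Im}b/q,\ y\big).
\]
Since $\partial_\theta b$ is small, this is an analytic diffeomorphism between neighborhoods of the circle $\{\rho=0,\ y=0\}$. Composing $\mathbf F$ with its inverse shows that $f(\rho e^{i\theta},y)$ is analytic across $\rho=0$.

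Finally, apply Lemma~\ref{initial lemma} with $G=g(y)$. It shows that $f(z,y)-f(\nu z,y)=O(\rho^p)$, so this difference is $\rho^p$ times an analytic function of $(\rho,\theta,y)$. It also shows that this function equals $\op{Re}((1-\nu^p)ce^{ip\theta})$ at $\rho=0$, $y=0$. This gives \eqref{separation}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main thm}]
By Theorem~\ref{KW thm}, $\op{spt}T$ near $0$ is the graph of a $q$-valued function $u$, cyclically branched along the $C^{1,\mu_0}$ submanifold $\Gamma=\{(g(y),y)\}$. Away from $\Gamma$ its branches are $C^1$ and their graphs lie in the regular part of $T$. So they are smooth solutions of \eqref{mss}.

By \eqref{KW exp} and the bounds on $De$, the gradient $Du$ has a limit at $0$. This limit is zero, because the tangent plane is horizontal. The same formula gives $\op{ord}(0)=p/q$.

Now let $Z=(Z',u(Z'))$ be a singular point near $0$. It has density $q$ and branching order $p/q$. It is $(n-2)$-strongly non-isolated, because it lies on a $C^1$ submanifold of dimension $n-2$ consisting of such points. So Theorem~\ref{KW thm} applies at $Z$. Its formula \eqref{KW exp} provides an $n$-dimensional $C^1$ submanifold $\Sigma_Z$, tangent to $T$ at $Z$, such that
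\[
\op{dist}(X,\Sigma_Z)\le C_Z|X-Z|^{p/q}\qquad\text{for $X\in\op{spt}T$ near $Z$}.
\]
Since $u$ is Lipschitz, the tangent plane at $Z$ is a graph over $\R^n$. Hence $\Sigma_Z$ is locally the graph of a single-valued Lipschitz function over $\R^n$. At $X'\in\R^n$, every branch of $u$ differs from this function by $O(|X'-Z'|^{p/q})$. Thus $\op{ord}(Z')\ge p/q$.

These properties are unchanged by a rotation of $\R^n$, so we may arrange that $Dg(0)=0$. Theorem~\ref{pde thm} now applies.
\end{proof}

\end{document}
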